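\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Eg}{\mathbf{E}}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}

\begin{document}
\title{\bf Tree Geometry from Quasi-Stationary\\ Random Overlap Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Barra and De Sanctis derived Aizenman-Contucci identities for the Boltzmann
Random Overlap Structure (ROSt) at almost every temperature, and for
Quasi-Stationary ROSt's. Those identities constrain averages. We prove that
stationarity under the single Gaussian field of covariance $q^2$ also imposes an
almost sure constraint: the two smallest of $|q_{12}q_{34}|$, $|q_{13}q_{24}|$,
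$|q_{14}q_{23}|$ are equal. This is the four-point condition of an additive tree.
It holds asymptotically in the Boltzmann ROSt at every temperature, uniformly in
the a priori measure of the spins. The result extends to $q^p$ for every $p\ge2$
and fails for $p=1$. It is sharp, since up to scale every such tree occurs in a
Quasi-Stationary ROSt.
\end{abstract}

\section{Introduction}

Parisi's theory of the Sherrington-Kirkpatrick (SK) model arranges the
equilibrium states on a tree \cite{mpv}. One would like to explain this geometry
by a principle that does not involve solving the model. The natural candidate is
stability under the addition of an independent piece of the Hamiltonian, which
leads to the Aizenman-Contucci (AC) identities \cite{ac}. Barra and De Sanctis
\cite{bds} obtained such identities within the Random Overlap Structures of
\cite{ass}. They treated the Boltzmann ROSt at almost every temperature, and then
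Quasi-Stationary ROSt's in general. As further goals they named the
Ghirlanda-Guerra identities \cite{gg} and ultrametricity.

Arguin \cite{arguin} then derived Ghirlanda-Guerra identities from
Quasi-Stationarity and ergodicity. For Gibbs measures, identities and stability
are known wherever the pressure is differentiable \cite{pgg,ach}. The known
results on tree geometry need much more than one field. Arguin and Aizenman
\cite{aa} assume stationarity under infinitely many powers of the overlap, and
finitely many overlap values; Miller \cite{miller} relaxes the second assumption.
Panchenko's ultrametricity theorem \cite{pum} assumes the Ghirlanda-Guerra
identities for all powers. Aronow and Lopatto \cite{al} recently identified the
whole overlap array of the unperturbed Ising mixed even $p$-spin models, SK
included, by an argument based on the Parisi solution of those models. In the
opposite direction, Arguin and Chatterjee \cite{ach} observed that stability under
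one field does not imply ultrametricity.

We show that the SK field alone does force a tree, of a more general kind. Any
four replicas satisfy
\begin{equation}\label{four}
|q_{12}q_{34}|\ \ge\ \min\{|q_{13}q_{24}|,\,|q_{14}q_{23}|\}\ .
\end{equation}
This is Buneman's four-point condition \cite{buneman} for $-\ln|q_{ab}|$. It says
that, seen from any replica $0$, the ratios $|q_{ab}|/|q_{0a}q_{0b}|$ are
ultrametric wherever they are defined. We use no perturbation, no symmetry, no
assumption on the overlap values and no formula for the pressure. For the
particular models of \cite{al} the results there are stronger. Ours concern
arbitrary ROSt's and arbitrary a priori measures.

Several ideas are borrowed. The use of past increments of the field comes from
\cite{arguin}. Concentration of the disorder given a sampled configuration,
through log-concavity, appears for instance in \cite{bm}. Duplicating a forbidden
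configuration until it no longer fits in a Hilbert space is Panchenko's strategy
\cite{pum}. Our independence relation is patterned on forking independence in
model theory.

Section 2 fixes the definitions. Section 3 states and proves the main theorem.
Appendix A shows that its conclusion is sharp and that $p\ge2$ is needed.

\section{Setting, notation, basic tools}

Following \cite{ach}, a \emph{ROSt} is a random probability measure $\xi$ on the
unit ball of a separable Hilbert space, with overlap $q_{xy}=x\cdot y$. This
includes the discrete structures $(\Sigma,\tilde q,\xi)$ of \cite{ass,bds}, whose
kernel $\tilde q$ is the Gram matrix of a family of unit vectors.

Fix an integer $p$. Let $X_t$ be a centered Gaussian field, independent of $\xi$,
with
$$
\E X_t(x)X_t(y)=t\,q_{xy}^p\ .
$$
For $p=2$ this is a multiple of the field $\hat H$ of \cite{bds}. Replicas are
independent samples from a random measure, and $\langle\cdot\rangle$ is the
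average over the replicas and all the disorder.

\begin{definition}
A ROSt is \emph{Quasi-Stationary for $q^p$} if the law of the replica overlaps
$(q_{ab})_{a\ne b}$ is unchanged, for every $t>0$, when $\xi$ is replaced by the
probability measure proportional to $\exp(X_t(x)-t|x|^{2p}/2)\,\xi(dx)$.
\end{definition}

This is the standard notion, also called stochastic stability \cite{ach}. Its
derivative at $t=0$ gives the AC identities. The \emph{Boltzmann ROSt} of size $M$
is the SK Gibbs measure on the vectors $\tau/\sqrt M$, $\tau\in\{-1,1\}^M$. It is
the uniform measure reweighted by $e^{X_t}$, with $p=2$ and $t=\beta^2M/2$.

Besides Gaussian integration by parts, we use the following case of the
Brascamp-Lieb inequality \cite{bl}: \emph{reweighting a Gaussian measure by a
positive log-concave function does not increase the variance of any linear
functional.}

\section{Analysis of a ROSt in a strong field}

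We measure the failure of (\ref{four}) by
$$
\mathcal D=\big(\min\{|q_{13}q_{24}|,|q_{14}q_{23}|\}-|q_{12}q_{34}|\big)_+\ .
$$

\begin{theorem}\label{main}
Let $p\ge2$, and let $\langle\cdot\rangle_{\xi,t}$ refer to the probability
measure proportional to $e^{X_t(x)}\xi(dx)$. Then
$$
\lim_{t\to\infty}\ \sup_\xi\ \langle\mathcal D\rangle_{\xi,t}=0\ ,
$$
where the supremum is over all probability measures on the unit ball.
\end{theorem}

\begin{corollary}\label{cor}
The following hold.
\begin{itemize}
\item In every ROSt that is Quasi-Stationary for one power $q^p$, $p\ge2$,
inequality (\ref{four}) holds almost surely.
\item In the Boltzmann ROSt, $\langle\mathcal D\rangle\to0$ as $M\to\infty$ for
every $\beta>0$. This remains true, uniformly, if any function of the spins
independent of the couplings is added to the Hamiltonian.
\end{itemize}
\end{corollary}

\begin{proof}
Absorb the factor $e^{-t|x|^{2p}/2}$, or the added term, into $\xi$, and apply
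Theorem \ref{main} conditionally on $\xi$. In the first case
$\langle\mathcal D\rangle$ does not depend on $t$, so it is zero.
\end{proof}

In particular, in such a Quasi-Stationary ROSt, every bounded function $F$ of the
overlaps satisfies
\begin{equation}\label{poly}
\big\langle F\,(q_{12}^2q_{34}^2-q_{13}^2q_{24}^2)
(q_{12}^2q_{34}^2-q_{14}^2q_{23}^2)
(q_{13}^2q_{24}^2-q_{14}^2q_{23}^2)\big\rangle=0\ .
\end{equation}

The rest of this section proves Theorem \ref{main}. To each set of replicas we
attach the conditional mean of the field. The first two subsections establish the
limiting properties of these means. The last two deduce (\ref{four}) from those
properties alone.

\subsection{the mean field given the replicas}

Suppose the theorem is false. Then $\langle\mathcal D\rangle_{\xi_k,t_k}$ is
bounded away from zero along a sequence with $t_k\to\infty$. By the law of large
numbers we may replace $\xi_k$ by the empirical measure of a large sample. So
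$\xi_k$ has finite support $\Sigma\subset\R^d$, where $\Sigma$ and $d$ depend on
$k$. We mostly omit the index $k$. Constants never depend on it.

Put $\phi_x=x^{\otimes p}$ and realize $X_t(x)=W_t\cdot\phi_x$, where $W$ is a
standard Brownian motion in $(\R^d)^{\otimes p}$. We count time backwards:
$$
\F_T=\sigma(W_s:s\le t-T)\ ,\qquad
G^T(x)\propto\xi(x)e^{W_{t-T}\cdot\phi_x}\ ,\qquad G=G^0\ .
$$
Let $\PP$ be the joint law of $W$, of replicas $\sigma^1,\sigma^2,\dots$ from $G$,
and of an auxiliary independent Brownian motion $W'$. Write
$\sigma^{\le n}=(\sigma^1,\dots,\sigma^n)$, and write $G(\phi)$ for the mean of
$\phi$ under $G$. Juxtaposition, as in $Aw$, denotes the union of tuples.

For $A\in\Sigma^n$ define
\begin{equation}\label{bdef}
b^T_A=\sum_{a\in A}\phi_a-n\,\E\big[G(\phi)\mid\F_T,\ \sigma^{\le n}=A\big]\ .
\end{equation}
Thus $|b_A^T|\le2n$ and $b^T_\emptyset=0$. Take $0\le T<L$ and
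$U=W_{t-T}-W_{t-L}$. Given $\F_L$ and $\sigma^{\le n}=A$, the Gaussian law of
$(U,W_t-W_{t-T})$ is reweighted by $\prod_{a\in A}G(a)$, which is log-concave.
Integration by parts shows that $U/(L-T)$ has conditional mean $b_A^L$. The
Brascamp-Lieb inequality then gives, for $|y|\le1$,
\begin{equation}\label{var}
\E\Big[\Big(y\cdot\Big(\frac U{L-T}-b^L_A\Big)\Big)^2\ \Big|\
\F_L,\ \sigma^{\le n}=A\Big]\le\frac1{L-T}\ .
\end{equation}
Taking $T=0$ and conditioning on $m\ge n$ replicas, we get by Jensen's inequality
\begin{equation}\label{var2}
\E\big[(y\cdot(b^L_{\sigma^{\le m}}-b^L_A))^2\mid\F_L,\ \sigma^{\le n}=A\big]
\le1/L\ .
\end{equation}

By (\ref{bdef}), $b^T_{\sigma^{\le n}}$ is a reverse martingale in $T$. Pass to a
subsequence along which $\E|b^T_{\sigma^{\le n}}|^2$ has a limit $N_n(T)$ for all
integers $n,T$. Then $N_n(T)$ decreases to some $N_n(\infty)$. Choose
$T_k\to\infty$, $T_k\le t_k$, so slowly that
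$\E|b^{T_k}_{\sigma^{\le n}}|^2\to N_n(\infty)$ for every $n$, and set
$b_A=b_A^{T_k}$. Orthogonality of martingale increments gives
\begin{equation}\label{reg}
\varepsilon_n(T)^2:=\lim_k\E|b^T_{\sigma^{\le n}}-b_{\sigma^{\le n}}|^2
=N_n(T)-N_n(\infty)\longrightarrow0\quad(T\to\infty)\ .
\end{equation}
For fixed $L$ and large $k$, each $b_A$ is $\F_L$-measurable.

For a finite labelled family $I$ of points, let $\V_I$ consist of the tensors
$x_1\otimes\dots\otimes x_p$ with $x_i\in I$ and the tensors $b_B$ with
$B\subset I$. The \emph{type} of $I$ is the list of all overlaps in $I$ and all
scalar products in $\V_I$. It ranges in a compact subset of a Euclidean space that
does not depend on $k$. Pass to a further subsequence along which the type of
$\sigma^{\le n}$ converges in law for every $n$.

\begin{definition}
A \emph{configuration} is a type in the support of one of these limit laws.
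\end{definition}

Configurations of a given size form a compact set. Restrictions and relabellings
of configurations are configurations. We keep the vector notation for their
entries, and regard points with different labels as different points.

\begin{lemma}\label{orth}
In any configuration, if $A\subset B$ then $b_B-b_A$ is orthogonal to $\V_A$.
\end{lemma}

\begin{proof}
By (\ref{var2}) with $L=T_k$, this holds almost surely in the limit. It is a
closed condition, so it holds on the support.
\end{proof}

We shall also sample points in other ways. Call a sequence of joint laws of
$W,W'$ and $n$ points \emph{tame} if their densities with respect to the law of
$(W,W',\sigma^{\le n})$ are bounded in $L^2$. By the Cauchy-Schwarz inequality,
any limit law of the type under tame sampling is carried by configurations.

Let $R_T(x)=G^T(x)/G(x)=G^T\big(e^{(W_t-W_{t-T})\cdot(\phi-\phi_x)}\big)$.
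Jensen's inequality gives $\E[R_T(x)^{\pm m}\mid\F_T]\le e^{2m^2T}$ for integers
$m\ge1$. This has two consequences for fixed $T$. First, every moment of
$R_T(\sigma^1)$ is bounded, so sampling from measures bounded by a constant times
$G^T$ is tame. Second, by Bayes' formula and H\"older's inequality, the law of $m$
further replicas given $\F_T$ and $\sigma^{\le n}$ is at most
$C(n,m,T)(G^T)^{\otimes m}$. In particular, if $S\subset\Sigma$ is determined by
$\F_T$ and $\sigma^{\le n}$, then
\begin{equation}\label{small}
\PP\big(\sigma^{n+1}\in S,\ G^T(S)<e^{-K}\big)\le C(n,T)\,e^{-K}\ .
\end{equation}

We now set up the basic integration by parts. Fix $n\ge0$, $K\ge1$, $s\ge0$ and
integers $T<L$. For each $A\in\Sigma^n$ let the following be given:
\begin{itemize}
\item a set $S=S(A)\subset\Sigma$ and tensors $y(A,w)$ of norm at most one, all
$\F_L$-measurable;
\item deterministic vectors $\psi(A,w)$ of norm at most one;
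\item a weight $\chi(A)\in[0,1]$, determined by $\F_L$ and $U$, which is
$\lambda$-Lipschitz in $U$ and vanishes if $G^T(S)\le e^{-2K}$.
\end{itemize}
For $0\le u\le s$ define the probability measure
$$
\mu_u(w)\propto\mathbf 1_S(w)\,G^T(w)\,e^{W'_u\cdot\psi(A,w)}\ .
$$

\begin{lemma}\label{ibp}
With $A=\sigma^{\le n}$, and uniformly in $u\le s$,
\begin{multline*}
\limsup_k\Big|\E\,\chi\sum_w\mu_u(w)\,y(A,w)\cdot
\big(b_{Aw}-b_A-\phi_w+\mu_u(\phi)\big)\Big|\\
\le\lambda+\varepsilon_n(T)+C(T,K,s)\big(\varepsilon_{n+1}(L)+(L-T)^{-1/2}\big)\ .
\end{multline*}
\end{lemma}

\begin{proof}
Integrate by parts in $U$ against the weight $\chi\,\mu_u(w)\prod_{a\in A}G(a)$.
Up to an error at most $\lambda$, which comes from $\nabla\chi$, we obtain
$$
\E\,\chi\sum_w\mu_u(w)\frac{y\cdot U}{L-T}
=\E\,\chi\sum_w\mu_u(w)\,y\cdot
\Big(\sum_{a\in A}\phi_a-nG(\phi)+\phi_w-\mu_u(\phi)\Big)\ .
$$
On the right, conditioning on $(\F_T,A,W')$ turns $\sum_a\phi_a-nG(\phi)$ into
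$b_A^T$. Replacing this by $b_A$ costs $\varepsilon_n(T)$.

On the left, view $w$ as $\sigma^{n+1}$ with density
$$
\chi\,\mu_u(w)/G(w)\le e^{2K}R_T(w)\,e^{W'_u\cdot\psi(A,w)}\,
\mu_0(e^{-W'_u\cdot\psi})\ .
$$
Its $L^2$ norm is at most $C(T,K,s)$. By Cauchy-Schwarz, (\ref{var}) and
(\ref{reg}), replacing $U/(L-T)$ by $b_{Aw}$ costs the last term of the bound.
\end{proof}

The cutoff we shall use is
$$
\chi_K(S)=\min\{1,(2+K^{-1}\ln G^T(S))_+\}\ .
$$
It is $2/K$-Lipschitz in $U$. It equals one if $G^T(S)\ge e^{-K}$ and zero if
$G^T(S)\le e^{-2K}$.

\subsection{the effect of one more replica}

Let $I$ be a configuration, $A\subset I$ and $w\in I\setminus A$. A \emph{copy of
$w$ over $A$} is an extension of $I$ to a configuration $Iw'$ in which $(A,w')$
has the same type as $(A,w)$.

\begin{lemma}\label{ghost}
There is a finitely supported probability on the copies of $w$ over $A$, with
expectation $\Eg$, such that
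\begin{equation}\label{gh}
y\cdot(b_{Aw}-b_A)=y\cdot\phi_w-\Eg\,y\cdot\phi_{w'}\qquad\text{for all }y\in\V_I\ .
\end{equation}
We call such a random copy a \emph{ghost} of $w$ over $A$.
\end{lemma}

\begin{proof}
Write $I=(A,w,X)$ with $|A|=n$, and let $\mathcal U$ be the open
$\delta$-neighbourhood of its type. For some $\eta>0$ and all large $k$, the type
of $\sigma^{\le|I|}$ lies in $\mathcal U$ with probability at least $2\eta$. In
the finite systems put
$$
S(A)=\{w:\ \PP(\mathcal U\mid\F_L,\ \sigma^{\le n+1}=(A,w))\ge\eta\}\ .
$$
Then $\PP(\sigma^{n+1}\in S)\ge\eta$. By (\ref{small}), $\E\chi_K(S)\ge\eta/2$
once $K$ is large in terms of $T$ and $\eta$, whatever $L$ is.

Sample as follows. Take $A=\sigma^{\le n}$ under the weight
$\chi_K(S)/\E\chi_K(S)$. Take $w,w'$ independently from $\mu_0$. Finally, using
fresh randomness, take $X$ from the $\PP$-conditional law of the remaining
replicas given $\F_L$, $\sigma^{\le n+1}=(A,w)$ and $\mathcal U$. This last law is
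bounded by a constant times a power of $G^L$, so the sampling is tame. The type of
$(A,w,X)$ lies in $\mathcal U$. Since $w'\in S$, the type of $(A,w')$ is within
$\delta$ of the prescribed type of $(A,w)$.

For $y\in\V_{AwX}$, the average of $y$ over $X$ is a bounded $\F_L$-measurable
function of $(A,w)$. Apply Lemma \ref{ibp} to it with $s=0$. If $T$, then $K$,
then $L$ are chosen large, the mean of $y\cdot(b_{Aw}-b_A-\phi_w+\phi_{w'})$ is at
most $\delta$ in absolute value for large $k$.

Let $k\to\infty$ and then $\delta\to0$ along subsequences. We obtain a probability
on the compact set of copies that satisfies (\ref{gh}). Since (\ref{gh}) involves
finitely many averages, Carath\'eodory's theorem gives one with finite support.
\end{proof}

\begin{lemma}\label{mono}
Let $(A,w,x)$ be a configuration and $0\le j<p$. Let $f$ be a linear combination
of $j$-fold tensor products of points of $A$, with $f=1$ if $j=0$. Put
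$f(x)=f\cdot x^{\otimes j}$. Then
$$
f(x)\ (b_{Aw}-b_A)\cdot(f\otimes x^{\otimes(p-j)})\ge0\ .
$$
\end{lemma}

\begin{proof}
The idea is that, under a new Gaussian field, the weight of a subset cannot grow
faster than that of the whole set.

Fix the coefficients of $f$, scaled so that their absolute values sum to at most
one. Then $f$ is defined for every tuple $A$. Put
$$
\psi_x=f(x)x^{\otimes(p-j)}\ ,\qquad y_x=f\otimes\psi_x\ ,\qquad
r(x|B)=(b_{Bx}-b_B)\cdot y_x\ .
$$
Note that $y_x\cdot\phi_{x'}=\psi_x\cdot\psi_{x'}$. By Lemma \ref{orth}, the claim
is $r(x|A)\ge r(x|Aw)$. Suppose it fails. Then there are $r_0\in\R$ and
$\delta,\eta>0$ such that the sets
$$
S=\{x:r(x|A)\le r_0-\delta\}\ ,\qquad S'=\{x\in S:r(x|Aw)\ge r_0+\delta\}
$$
satisfy $\PP(\sigma^{n+2}\in S')\ge2\eta$ for large $k$, where
$(A,w)=\sigma^{\le n+1}$. By (\ref{small}), if $K$ is large in terms of $T$,
\begin{equation}\label{big}
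\PP(G^T(S')\ge e^{-K})\ge\eta\ .
\end{equation}

With $\E'$ the average over $W'$, define the growth rate
$$
\Gamma(S)=\frac2s\,\E'\ln\mu_0(e^{W'_s\cdot\psi})
=\frac1s\int_0^s\E'\big[\mu_u(|\psi|^2)-|\mu_u(\psi)|^2\big]\,du\ .
$$
The equality is It\^o's formula. The first expression shows that $\Gamma(S)$ is
$4/s$-Lipschitz in $U$. The bracket in the second equals
$\sum_x\mu_u(x)\,y_x\cdot(\phi_x-\mu_u(\phi))$.

Let $g$ be $0$ below $r_0-\delta$, $1$ above $r_0-\delta/2$, and linear in
between. Apply Lemma \ref{ibp} with $\chi=\chi_K(S)g(\Gamma(S))$, so that
$\lambda=2/K+8/(\delta s)$, and average over $u$. This gives
$\limsup_k\E\chi(\Gamma(S)-r_0+\delta)\le\rho$, where $\rho$ is the bound of that
lemma. The integrand is nonnegative, so
$$
\limsup_k\PP\big(G^T(S)\ge e^{-K},\ \Gamma(S)\ge r_0-\delta/2\big)\le2\rho/\delta\ .
$$
The same argument for $S'$, with base $Aw$ and reversed inequalities, gives a
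bound $\rho'$ and
$$
\limsup_k\PP\big(G^T(S')\ge e^{-K},\ \Gamma(S')\le r_0+\delta/2\big)\le2\rho'/\delta\ .
$$
If $G^T(S')\ge e^{-K}$, the inclusion $S'\subset S$ gives
$\Gamma(S')\le\Gamma(S)+2K/s$. So for $s>2K/\delta$ these two events cover the
event in (\ref{big}). Choosing $T,K,s,L$ large, in this order, makes $\rho+\rho'$
as small as we wish. This contradicts (\ref{big}).
\end{proof}

\begin{lemma}\label{root}
In every configuration $q_{xy}^p\ge0$. Under the limit law, almost surely,
$b_3\cdot\phi_2=0$ implies $|q_{23}|\le|q_{12}|$.
\end{lemma}

The first statement is trivial for even $p$. For odd $p$ it is an analogue of
Talagrand's positivity principle (see \cite{book}).

\begin{proof}
Let $P(x,\cdot)$ be the law of $\sigma^2$ given $\F_L$ and $\sigma^1=x$. Given
$\F_L$, this Markov kernel is self-adjoint and positive semidefinite with respect
to the law of $\sigma^1$. Also $b_x^L=\phi_x-P\phi(x)$. Fix $j\ge1$ and let
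$g_a=P^j\phi(\sigma^a)$. By the spectral theorem,
\begin{equation}\label{spec}
\E|g_1-g_2|^2\le2\sup_{0\le\theta\le1}\theta^{2j}(1-\theta)\le1/j\ .
\end{equation}
Run the chain $x_0=\sigma^1,x_1,\dots,x_j$ with fresh randomness. For fixed $L$
this is tame, and $(x_i,x_{i+1})$ has the law of $(\sigma^1,\sigma^2)$ given
$\F_L$. Write $\lesssim$ for inequality up to an error that vanishes in $L^1$ when
$k\to\infty$ and then $L\to\infty$. We have
$$
0\lesssim b_{x_{i+1}}\cdot\phi_2\lesssim b_{x_ix_{i+1}}\cdot\phi_2
\lesssim b_{x_i}\cdot\phi_2\ .
$$
The first two steps are Lemma \ref{mono} with $f=1$. The third follows from
(\ref{var2}) and (\ref{reg}), because $x_{i+1}$ is independent of $\sigma^2$ given
$(\F_L,x_i)$. Now $\phi_1-g_1$ is the average over the chain of
$\sum_{i<j}b^L_{x_i}$. Hence
\begin{equation}\label{sand}
0\lesssim q_{12}^p-g_1\cdot\phi_2\lesssim j\,b_1\cdot\phi_2\ .
\end{equation}
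Combine the lower bound with the upper bound for replica $3$ in place of $1$. By
(\ref{spec}), in the limit law,
$$
\E\big(q_{23}^p-q_{12}^p-j\,b_3\cdot\phi_2\big)_+\le j^{-1/2}\ .
$$
The proof of the lower bound in (\ref{sand}) also applies to a chain started at
$\sigma^2$ and tested against $\phi_{x_j}$. Averaging over $x_j$ gives
$g_1\cdot g_2\lesssim g_1\cdot\phi_2\lesssim q_{12}^p$. Since
$g_1\cdot g_2\ge-|g_1-g_2|^2$, the negative part of $q_{12}^p$ has mean at most
$1/j$ in the limit. Letting $j\to\infty$ proves both statements.
\end{proof}

\subsection{the independence relation}

From now on we work only with configurations. For $x\notin B$ put
$$
h(x|B)=b_B\cdot\phi_x\ .
$$
By Lemma \ref{mono}, $h(x|B)$ is nondecreasing in $B$. We say that $x$ is
\emph{independent of $w$ over $A$}, and write $x\ind_Aw$, if $h(x|Aw)=h(x|A)$. For
a ghost $w'$ of $w$ over $A$, (\ref{gh}) gives
\begin{equation}\label{hg}
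h(x|Aw)-h(x|A)=q_{wx}^p-\Eg\,q_{w'x}^p\ .
\end{equation}
Define also
$$
J_A(w,x)=b_{Aw}+b_{Ax}-b_{Awx}-b_A\ .
$$
By Lemma \ref{orth}, $J_A(w,x)\cdot\phi_x=h(x|Aw)-h(x|A)$.

\begin{lemma}\label{calc}
The following hold in every configuration $I$.
\begin{enumerate}
\item[(i)] A ghost $w'$ of $w$ over $A$ satisfies $h(w'|I)=h(w'|Aw)$.
\item[(ii)] $x\ind_Aw$ if and only if $J_A(w,x)=0$. In particular, independence is
symmetric.
\item[(iii)] Let $Iv$ be a configuration with $h(v|I)=h(v|C)$ for some
$C\subset I$. Then $h(x|Bv)=h(x|B)$ whenever $C\subset B\subset I$ and
$x\in I\setminus B$.
\item[(iv)] If the vectors $(q_{aw})_{a\in A}$ and $(q_{ax})_{a\in A}$ are
linearly independent, then $x\ind_Aw$.
\item[(v)] If $I=Bw$, there is a copy $w^\circ$ of $w$ over $B$ with
$w\ind_Bw^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The difference $(b_I-b_{Aw})\cdot\phi_{w'}$ is nonnegative. By (\ref{gh}) its
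mean is $(b_I-b_{Aw})\cdot(\phi_w-b_{Aw}+b_A)$, which is zero by Lemma \ref{orth}.

(ii) Write $J=J_A(w,x)$. It suffices to prove $|J|^2\le J\cdot\phi_x$. Let $x'$ be
a ghost of $x$ over $A$, and $x''$ a ghost of $x$ over $Aw$. Since
$J=(b_{Ax}-b_A)-(b_{Awx}-b_{Aw})$, two applications of (\ref{gh}) give
$$
|J|^2=\Eg\,J\cdot\phi_{x''}-\Eg\,J\cdot\phi_{x'}\ .
$$
We also have $J=D-D'$, with $D=b_{Aw}-b_A$ and $D'=b_{Awx}-b_{Ax}$. By
monotonicity, both $D$ and $D'$ have nonnegative scalar product with $\phi_{x'}$
and with $\phi_{x''}$. By (i), $D'\cdot\phi_{x'}=0$, so $J\cdot\phi_{x'}\ge0$.
Since $x''$ is a copy of $x$ over $Aw$,
$$
J\cdot\phi_{x''}\le D\cdot\phi_{x''}=D\cdot\phi_x=J\cdot\phi_x\ .
$$

(iii) Monotonicity gives $v\ind_Bx$. Apply (ii).

(iv) Choose $u_1,u_2$ in the span of $A$ with $u_1\cdot w=u_2\cdot x=1$ and
$u_1\cdot x=u_2\cdot w=0$. For $1\le j<p$ take
$f=u_1^{\otimes j}\pm u_2^{\otimes j}$. Then $f(x)=\pm1$, and $f(w)=f(w')=1$ for a
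ghost $w'$ of $w$ over $A$. Lemma \ref{mono} and (\ref{gh}) give
$\pm(q_{wx}^{p-j}-\Eg q_{w'x}^{p-j})\ge0$. Thus $\Eg q_{w'x}^m=q_{wx}^m$ for
$1\le m<p$, while $\Eg q_{w'x}^p\le q_{wx}^p$ by (\ref{hg}). As $p\ge2$, we have
$\Eg q_{w'x}=q_{wx}$ and $\Eg q_{w'x}^2\le q_{wx}^2$. Hence $q_{w'x}=q_{wx}$, and
(\ref{hg}) vanishes.

(v) The copies of $w$ over $B$ form a compact set, which is nonempty by Lemma
\ref{ghost}. Choose $w^\circ$ minimizing $q_{ww^\circ}^p$. A ghost of $w^\circ$
over $B$ is again a copy of $w$. So (\ref{hg}) gives $h(w|Bw^\circ)\le h(w|B)$,
and equality follows by monotonicity.
\end{proof}

\subsection{the four-point condition}

Consider a configuration made of two points $a,c$ and a set $V$ of further points.
For $v\in V$ put $z(v)=(q_{va},q_{vc})\in\R^2$. Given $A\subset V$, we call $V$
\emph{neutral over $A$} if
$$
h(a|Vc)=h(a|Ac)\qquad\text{and}\qquad h(c|Va)=h(c|Aa)\ .
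$$
In that case $V'$ is neutral over $A'$ whenever $A\subset A'\subset V'\subset V$.

\begin{lemma}\label{chain}
Let $V$ be neutral over $A$, let $a,c$ be dependent over $A$, and let
$v\in V\setminus A$ satisfy $a\ind_{Av}c$. Put $v_0=v$. Successively enlarge the
configuration by a ghost $v_{i+1}$ of $v_i$ over $A$, and stop at the first $\tau$
such that $a,c$ are dependent over $Av_\tau$. Then the enlarged sets are neutral
over $A$, we have $1\le\Eg\tau<\infty$, and
\begin{equation}\label{stop}
z(v)^{\otimes p}=(\Eg\tau)\,\Delta+\Eg\,z(v_\tau)^{\otimes p}\ ,
\end{equation}
where $\Delta\in(\R^2)^{\otimes p}$ depends only on the type of $(A,a,c)$.
\end{lemma}

\begin{proof}
Neutrality is preserved by Lemma \ref{calc}(i) and (iii).

Write $\equiv$ for equality of the scalar products with all $p$-fold tensor
products of $a$ and $c$. Let $\Delta$ be the array of these scalar products for
$J_A(a,c)$. Its entry $\Delta_{a\dots a}=h(a|Ac)-h(a|A)$ is positive.

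Neutrality gives $a\ind_{Ac}v$. By Lemma \ref{calc}(ii) and Lemma \ref{orth},
$$
b_{Acv}-b_{Ac}=b_{Aacv}-b_{Aac}\equiv0\ .
$$
Likewise $b_{Aav}\equiv b_{Aa}$. Since $J_{Av}(a,c)=0$, it follows that
$$
b_{Av}-b_A=b_{Aav}+b_{Acv}-b_{Aacv}-b_A\equiv J_A(a,c)\ .
$$
So (\ref{gh}) reads $z(v)^{\otimes p}-\Eg z(v_1)^{\otimes p}=\Delta$. The same
holds at every step before $\tau$, whence
$$
z(v)^{\otimes p}=\Eg(\tau\wedge m)\,\Delta+\Eg\,z(v_{\tau\wedge m})^{\otimes p}\ .
$$
The entry $a\dots a$ gives $\Eg\tau\le2/\Delta_{a\dots a}$. Let $m\to\infty$.
\end{proof}

\begin{lemma}\label{key}
Let $(e,v,a,c)$ be a configuration with $z(e),z(v)$ linearly independent, and let
$A$ be $\{e\}$ or $\emptyset$. If $\{e,v\}$ is neutral over $A$, then $a\ind_Ac$.
\end{lemma}

\begin{proof}
\emph{The case $A=\{e\}$.} Suppose $a,c$ are dependent over $e$. By Lemma
\ref{calc}(iv), $a\ind_{ev}c$. Together with neutrality this gives
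\begin{equation}\label{ties}
h(a|ev)=h(a|evc)=h(a|ec)\ ,\qquad h(c|ev)=h(c|eva)=h(c|ea)\ .
\end{equation}
For every $m$ we build a configuration $(e,v,a_1,\dots,a_m,c_1,\dots,c_m)$ with
two properties. Each $(e,v,a_i,c_j)$ has the type of $(e,v,a,c)$, and
\begin{equation}\label{sat}
h(x|\text{all other points})=h(x|ev)\qquad\text{for }x=a_i,\,c_i\ .
\end{equation}
Both hold for $m=1$. To add a point, let $w$ be $a_1$ or $c_1$, let $B$ be the set
of all other points, and take $w^\circ$ from Lemma \ref{calc}(v). The first
property is preserved. Moreover
$$
h(w^\circ|Bw)=h(w^\circ|B)=h(w|B)=h(w|ev)=h(w^\circ|ev)\ .
$$
This is (\ref{sat}) for $w^\circ$, and Lemma \ref{calc}(iii) preserves (\ref{sat})
for the old points.

Fix $i$ and take $(a_i,c_i)$ as the distinguished pair. By (\ref{ties}) and
(\ref{sat}), the remaining points are neutral over $e$. For $j\ne i$,
$$
h(c_i|ea_j)=h(c|ea)=h(c_i|\text{all other points})\ ,
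$$
so $a_i,c_i$ are independent over $ea_j$. In the same way they are independent
over $ec_j$. Thus Lemma \ref{chain} applies with starting point $v$, and with any
starting point $x\in\{a_j,c_j\}$, $j\ne i$.

At the stopping time the pair is dependent over $ev_\tau$, so $z(v_\tau)\in\R z(e)$
by Lemma \ref{calc}(iv). Eliminating $\Delta$ between the identities (\ref{stop})
for $x$ and for $v$ gives
$$
\frac{z(x)^{\otimes p}}{\Eg\tau_x}-\frac{z(v)^{\otimes p}}{\Eg\tau_v}
\in\R\,z(e)^{\otimes p}\ .
$$
View these tensors as $2\times2^{p-1}$ matrices. If $z(x)$ and $z(v)$ were
linearly independent, the left side would have rank two, because $p\ge2$. Hence
$z(x)\in\R z(v)$.

This says that the vector $d_i=q_{vc}\,a_i-q_{va}\,c_i$ is orthogonal to $a_j$ and
$c_j$ for $j\ne i$. So $d_1,\dots,d_m$ are orthogonal, and $|d_i|\le2$. But
$$
d_i\cdot e=q_{vc}q_{ea}-q_{va}q_{ec}
$$
is a nonzero number that does not depend on $i$ or $m$. For large $m$ this
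contradicts Bessel's inequality.

\emph{The case $A=\emptyset$.} The set $\{e,v\}$ is neutral over $e$ and over $v$,
so the first case gives $a\ind_ec$ and $a\ind_vc$. Suppose $a,c$ are dependent
over $\emptyset$. Apply Lemma \ref{chain} with $V=\{e,v\}$, starting from $e$ or
from $v$.

If $z(v_\tau)\ne0$, it is linearly independent of $z(x)$ for some $x\in\{e,v\}$.
The set $\{v_\tau,x\}$ is neutral over $v_\tau$, so the first case gives
$a\ind_{v_\tau}c$. This contradicts the definition of $\tau$. Hence $z(v_\tau)=0$
always. By (\ref{stop}), $z(e)^{\otimes p}$ and $z(v)^{\otimes p}$ are then both
multiples of $\Delta$, which contradicts their linear independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a configuration $(1,2,3,4)$ with $\mathcal D>0$. Call $13$, $14$, $23$, $24$
the \emph{cross pairs}. We claim that each cross pair is independent over
$\emptyset$.

The claim concerns only the types of the cross pairs. Consider the configurations
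that have these four types and whose values of $q_{12}^p$ and $q_{34}^p$ are no
larger than the given ones. They form a compact set. All of them have
$\mathcal D>0$, since $q^p=|q|^p$ by Lemma \ref{root}. So we may assume that our
configuration minimizes $q_{12}^p+q_{34}^p$ in this set.

Then $1\ind_{34}2$. Otherwise, by (\ref{hg}), replacing $1$ by a suitable copy
over $\{3,4\}$ would lower $q_{12}^p$. Likewise $3\ind_{12}4$. Also
$\mathcal D>0$ implies
$$
q_{12}q_{34}\ne q_{13}q_{24}\ ,\qquad q_{12}q_{34}\ne q_{14}q_{23}\ .
$$
So for each cross pair $(a,c)$, with remaining points $e,v$, the vectors
$z(e),z(v)$ are linearly independent, and $a\ind_{ev}c$ by Lemma \ref{calc}(iv).
Every pair is therefore independent over the other two points. In other words, for
each of the four points $x$,
\begin{equation}\label{two}
h(x|\text{any two others})=h(x|\text{all three others})\ .
\end{equation}

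By (\ref{two}), $\{e,v\}$ is neutral over $e$ and over $v$. Lemma \ref{key} shows
that each cross pair is independent over either remaining point. In particular
$2\ind_34$ and $3\ind_21$. With (\ref{two}) this gives
$$
h(2|3)=h(2|134)\ ,\qquad h(3|2)=h(3|124)\ .
$$
So $\{1,4\}$ is neutral over $\emptyset$ for the pair $(2,3)$, and Lemma \ref{key}
gives $2\ind_\emptyset3$. The other cross pairs follow by symmetry. This proves
the claim.

Thus in every configuration with $\mathcal D>0$ we have $b_3\cdot\phi_2=0$ and
$b_1\cdot\phi_4=0$. By Lemma \ref{root} and exchangeability, almost surely on
$\{\mathcal D>0\}$ we get $|q_{23}|\le|q_{12}|$ and $|q_{14}|\le|q_{34}|$. Their
product gives $\mathcal D=0$. So $\mathcal D=0$ almost surely under the limit law,
contrary to the choice of $(\xi_k,t_k)$.
\end{proof}

\appendix

\section{Realization of all trees by Quasi-Stationary ROSt's}

The next theorem shows that (\ref{four}) is the only scale-invariant pointwise
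constraint on positive overlaps. Its case $n=3$ shows that (\ref{four}) cannot be
replaced by ultrametricity.

\begin{theorem}\label{sharp}
Let $p\ge2$ and $n\ge3$. Let $c_{ab}=c_{ba}>0$, $1\le a\ne b\le n$, satisfy
(\ref{four}) for all distinct indices. For every small enough $\theta>0$ there is
a discrete ROSt of unit vectors, Quasi-Stationary for $q^p$, in which $n$ replicas
have overlaps $\theta c_{ab}$ with positive probability.
\end{theorem}

\begin{proof}
We first apply the Farris transform (see \cite{ss}). For $a,b<n$ put
$u_{ab}=c_{ab}/(c_{an}c_{bn})$. Let $u_*$ be the least of these numbers, and put
$u_{an}=u_*$. By (\ref{four}), $u$ is ultrametric. Also
$\theta c_{ab}=\lambda_a\lambda_bu_{ab}$, with $\lambda_a=\sqrt\theta\,c_{an}$ for
$a<n$ and $\lambda_n=\sqrt\theta/u_*$.

Represent $u$ by a rooted tree with leaves $1,\dots,n$. Its interior vertices
$\nu$ carry values $u_\nu>0$ that increase away from the root, and $u_{ab}$ is the
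value at the last common ancestor of $a$ and $b$. Let $\nu^-$ be the parent of
$\nu$, with $u_{\nu^-}=0$ at the root. Take $\theta$ so small that
$\lambda_l^2u_{l^-}\le1/2$ for each leaf $l$, and put $u_l=\lambda_l^{-2}$.

A state is a leaf $l$ together with an index $i_\nu\in\mathbb N$ for each vertex
$\nu\le l$ on the path from the root to $l$. Write $i|\nu$ for the indices up to
and including $\nu$. Give the state the unit vector and the weight
$$
\lambda_l\sum_{\nu\le l}\sqrt{u_\nu-u_{\nu^-}}\;e_{\nu,i|\nu}\ ,\qquad
\exp\Big(\lambda_l^p\sum_{\nu\le l}\eta_{\nu,i|\nu}\Big)\ .
$$
Here the vectors $e$ are orthonormal. For each $\nu$ and each choice of the
earlier indices, $(\eta_{\nu,i|\nu})_{i_\nu\in\mathbb N}$ is an independent
Poisson process of intensity $e^{-m_\nu\eta}d\eta$. For fixed $l$ the weights form
a Ruelle cascade. They are summable if $m_\nu/\lambda_l^p$ increases strictly
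along the path and stays in $(0,1)$ \cite[Chapter 2]{book}.

Reweighting by $e^{X_t}$ amounts to adding to each $\eta_{\nu,i|\nu}$ an
independent centered Gaussian of variance $s_\nu=t(u_\nu^p-u_{\nu^-}^p)$. In law,
this shifts each Poisson process by $m_\nu s_\nu/2$, with its independent subtrees
carried along. So, up to a relabelling that preserves overlaps, the weights with
leaf $l$ are multiplied by $e^{t\kappa_l/2}$, where
$$
\kappa_l=\lambda_l^p\sum_{\nu<l}m_\nu(u_\nu^p-u_{\nu^-}^p)
+\frac{m_l}{\lambda_l^p}\big(1-(\lambda_l^2u_{l^-})^p\big)\ .
$$
Choose the interior $m_\nu$ positive and strictly increasing away from the root.
Take them so small that, for every $l$, the first term of $\kappa_l$ and all
interior ratios $m_\nu/\lambda_l^p$ are below $1/8$. Then choose $m_l$ to make
$\kappa_l=1/4$. This gives $1/8<m_l/\lambda_l^p\le1/3$, so the weights are
summable. The factor $e^{t/8}$ is common to all states, so the normalized structure
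is Quasi-Stationary. The $n$ states with all indices equal to one have positive
weights and overlaps $\theta c_{ab}$.
\end{proof}

To see that $p\ge2$ is needed, take two independent Poisson-Dirichlet sequences
$(\pi_i)$ and $(\pi'_j)$ with parameters $(1/2,0)$. Give the state $(i,j)$ the
weight $\pi_i\pi'_j$, and use the kernel
$$
c=\tfrac13\mathbf 1_{i=i'}+\tfrac23\mathbf 1_{j=j'}\ .
$$
A field of covariance $c$ acts on the two factors separately and preserves the law
of each. So this structure is Quasi-Stationary for the first power of $c$. On the
four corners of a rectangle, however, the three products are $0$, $1/9$ and $4/9$.
The same example satisfies all the AC identities with $c$ in place of $q^2$, and
violates (\ref{poly}) under the same substitution. Hence (\ref{poly}) is not a
formal consequence of the AC identities.

\section*{Conclusions and Outlook}

The stationarity that yields the AC identities also yields a tree. One Gaussian
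field of covariance $q^p$, $p\ge2$, forces the four-point condition in every
Quasi-Stationary ROSt, and asymptotically in the Gibbs measure over any a priori
measure. By Theorem \ref{sharp}, the freedom left on positive overlaps is exactly
that of multiplying an ultrametric matrix by a factor for each state.

Three questions are left open. The proof uses compactness and gives no rate in
Theorem \ref{main}. For even $p$ it does not describe the signs of the overlaps.
Finally, it determines the geometry but not the weights. It is natural to ask
whether, up to signs, every ROSt that is Quasi-Stationary for $q^2$ is a limit of
mixtures of cascades like those of Appendix A.

\end{document}
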